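\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Logarithmic blow-up of the critical norm]{Logarithmic blow-up of the critical norm for a supercritical semilinear heat equation}
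\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of $u_t=\Delta u+|u|^{p-1}u$ with $p>(n+2)/(n-2)$ which blow up at a finite time $T$ in a uniformly $C^{2+\alpha}$ domain of $\R^n$. We prove that the scaling critical integral $\int|u|^{n(p-1)/2}dx$ tends to infinity, and that it is at least $c|\log(T-t)|$ unless $2(p+1)/(p-1)$ is an integer. This rate is optimal. Nothing is assumed on the sign, the symmetry or the type of blow-up. The condition on $p$ removes only $n-3$ exponents, and it cannot be dropped: for $n=6$ and $p=7/3$ we construct a solution whose critical integral is comparable to $|\log(T-t)|^{3/4}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper is concerned with the problem
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&u_t=\Delta u+|u|^{p-1}u, &&x\in\Omega,\ t>0,\\
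&u=0, &&x\in\partial\Omega,\ t>0,\\
&u(\cdot,0)=u_0, &&x\in\Omega,
\end{aligned}
\right.
\end{equation}
in a domain $\Omega\subset\R^n$ with $n\ge3$. The scaling $u\mapsto r^{2/(p-1)}u(rx,r^2t)$ preserves the equation and the norm of $L^{q_c}$, where $q_c:=n(p-1)/2$. If $q_c>1$, each $u_0\in L^{q_c}(\Omega)$ generates a unique classical $L^{q_c}$-solution \cite{BC,We}. This means a classical solution in $C([0,T);L^{q_c}(\Omega))\cap L^\infty_\loc((0,T);L^\infty(\Omega))$. Its $L^\infty$ norm blows up if the maximal existence time $T$ is finite. Giga and Kohn \cite[Section 7]{GK} asked whether other norms blow up too, and at what rate. See \cite[Open problem 7]{BC} for the critical norm.

Mizoguchi and Souplet \cite{MS} showed that type I blow-up forces the critical norm to diverge. For $p>p_S:=(n+2)/(n-2)$, Miura and Takahashi \cite{MT1} proved
\[
\limsup_{t\to T}\|u(\cdot,t)\|_{L^{q_c}(\Omega)}=\infty
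\]
without the type I assumption. They later replaced the upper limit with a limit for $\Omega=\R^n$ \cite{MT2}. Bounded critical norms do occur for $p=p_S$ and $n\le5$; see \cite{MTZ} for the present state of that case.

The best general rate known to us is due to Barker, Miura and Takahashi \cite{BMT}. For $p>p_S$ and $\Omega=\R^n$, they obtained
\begin{equation}\label{eq:4log}
\limsup_{t\to T}\frac{\|u(\cdot,t)\|_{L^{q_c}(\R^n)}}{\big(\log\log\log\log (T-t)^{-1/(2(p-1))}\big)^c}=\infty.
\end{equation}
In known examples the growth is much faster, and $\int|u|^{q_c}dx$ is often comparable to $|\log(T-t)|$. A lower bound of this order is proved in \cite{BMT} under the additional hypothesis $\sup_t\|u(\cdot,t)\|_{L^{q_c,\infty}(\R^n)}<\infty$. It is natural to ask whether that hypothesis is needed.

\begin{problem}
Let $p>p_S$ and $T<\infty$. Is it always true that
\begin{equation}\label{eq:LOG}\tag{LOG}
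\liminf_{t\to T}\frac{1}{|\log(T-t)|}\int_\Omega|u(x,t)|^{q_c}dx>0\,?
\end{equation}
\end{problem}

\subsection{Main theorems}
The answer depends on the number
\[
m:=\frac{2(p+1)}{p-1},\qquad\text{that is,}\qquad p=\frac{m+2}{m-2}.
\]
The range $p>p_S$ corresponds to $2<m<n$.

\begin{theorem}\label{th:main}
Let $n\ge3$, $p>p_S$, and let $\Omega\subset\R^n$ be a uniformly $C^{2+\alpha}$ domain with $0<\alpha<1$. Let $u$ be a classical $L^{q_c}$-solution of \eqref{eq:main} with finite maximal existence time $T$.
\begin{itemize}
\item[(i)] We have $\lim_{t\to T}\|u(\cdot,t)\|_{L^{q_c}(\Omega)}=\infty$.
\item[(ii)] If $m$ is not an integer, then \eqref{eq:LOG} holds. Moreover, there is $C>0$ such that
\begin{equation}\label{eq:exp}
\|u(\cdot,t)\|_{L^\infty(\Omega)}\le C\exp\Big(C\int_\Omega|u(x,t)|^{q_c}dx\Big)\quad\text{for }T/2\le t<T.
\end{equation}
\end{itemize}
\end{theorem}

Part (ii) covers every $p>p_S$ if $n=3$. For $n\ge4$ it omits the $n-3$ exponents $5,3,7/3,\dots,(n+1)/(n-3)$. The second theorem shows that \eqref{eq:LOG} does not extend to the whole supercritical range.

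\begin{theorem}\label{th:counter}
Let $n=6$, $p=7/3$ and $\Omega=\R^6$, so that $p_S=2$, $m=5$ and $q_c=4$. There is a compactly supported $u_0\in C^2(\R^6)$ whose solution blows up at a finite time $T$ and satisfies, as $t\to T$,
\[
\int_{\R^6}|u(x,t)|^4dx\asymp|\log(T-t)|^{3/4},\qquad
\|u(\cdot,t)\|_{L^\infty}\asymp\frac{|\log(T-t)|^{9/8}}{(T-t)^{3/4}}.
\]
In particular, both \eqref{eq:LOG} and \eqref{eq:exp} fail.
\end{theorem}

Let us describe the proofs and the origin of the ideas. Theorem \ref{th:main} (ii) comes from an $\eps$-regularity criterion which requires smallness at a single time (Theorem \ref{th:eps}). We then sum over scales, as in \cite{BMT,BP,Ta}. The constants in the criterion are controlled by the Giga--Kohn energy, which is bounded for every solution. No bound on a critical norm enters, and this is why the iterated logarithms in \eqref{eq:4log} disappear.

To prove the criterion, we select a scale with little dissipation, in the spirit of \cite{CN}. This gives a possibly singular self-similar solution that vanishes at the final time. As in \cite{ESS,MS,MT1}, we want to apply backward uniqueness, but here the limit is not known to be regular near spatial infinity. We obtain a half-space of regularity by Federer's dimension reduction \cite{Fe}. This step needs the absence of defect measures. The role of the condition $m\notin\N$ for that purpose is known from Wang and Wei \cite{WW}, who built on the theory in \cite{LW}. We prove what we need up to the boundary by a tangent measure argument of the kind used in \cite{AS}.

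The solution in Theorem \ref{th:counter} concentrates along two shrinking circles. Its cross section is a sign-changing steady state in $\R^5$, found in \cite{dPMPP} and shown to be nondegenerate in \cite{MW}. We twist this profile many times along each circle. In similarity variables, let $\mu$ be the thickness of the two tubes and $2d$ the angle between them. The reduced energy is $A\mu^2-B\mu^3d^{-3}$ with $B>0$, and the twist makes $A$ positive. Its gradient flow has an orbit with $\mu\asymp d^3$ and $\dot d\asymp-d^5$. Thus $\mu^{-1}\asymp|\log(T-t)|^{3/4}$, which is the size of the critical integral.

\begin{remark}[Optimality]
For $n\ge11$ and $p$ at or above the Joseph--Lundgren exponent, the solutions of Seki \cite{Se} and of Mukai and Seki \cite{MuS} satisfy $\int|u|^{q_c}dx\asymp|\log(T-t)|$; see \cite[Subsection 1.2]{BMT}. The same upper bound holds in a bounded domain for any type I solution with $|u|\le C|x|^{-2/(p-1)}$. Hence the rate in \eqref{eq:LOG} cannot be improved. Our constants depend on $u$ and are not explicit.
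\end{remark}

\begin{remark}[Exceptional exponents]
The condition $m\notin\N$ is used only in Lemma \ref{lem:defect}, to pass from $L^2_\loc$ to $L^{p+1}_\loc$ convergence. This passage is immediate if the blow-up is of type I or if $u$ is bounded in $L^{q_c,\infty}(\Omega)$. In these two cases, \eqref{eq:LOG} and \eqref{eq:exp} therefore hold for all $p>p_S$. We do not decide whether \eqref{eq:LOG} holds unconditionally for the exceptional pairs $(n,p)$ other than $(6,7/3)$.
\end{remark}

\begin{remark}[Domains]
Uniformly $C^{2+\alpha}$ means that, in a ball of fixed radius about each boundary point, $\Omega$ is the region above a graph with uniformly bounded $C^{2+\alpha}$ norm. This includes $\R^n$, half-spaces, and all bounded or exterior $C^{2+\alpha}$ domains. Uniformity is not part of the statement in \cite{MT1}; it is a restriction only when $\partial\Omega$ is noncompact. Convexity is not assumed.
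\end{remark}

\begin{remark}[Related constructions]
Type II blow-up along shrinking spheres and tubes was constructed in \cite{dPLMWZ,dPMWZ}. The profile of \cite{dPMPP} was used in \cite{dPMWZg} for infinite time blow-up at $p=p_S$, where linear estimates are also proved by compactness. Our topological argument follows the scheme of \cite{BK,MZ}.
\end{remark}

\subsection{Organization of this paper}
Section \ref{sec:energy} collects consequences of the weighted energy. Section \ref{sec:eps} contains the $\eps$-regularity theorem, and Section \ref{sec:proof} the proof of Theorem \ref{th:main}. Theorem \ref{th:counter} is proved in Section \ref{sec:counter}, which can be read independently. It uses a linear Liouville lemma given in Appendix \ref{sec:app}.

\subsection{Notation}
We set $\beta:=1/(p-1)$, $f(u):=|u|^{p-1}u$ and $\rho(y):=e^{-|y|^2/4}$. Note that
\[
m=2+4\beta=\frac{n(p+1)}{q_c},\qquad \frac12-\frac1{p+1}=\frac1m,\qquad q_c>p+1.
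\]
For $z=(a,b)\in\R^n\times\R$ and $r>0$, we write
\[
\begin{gathered}
Q_r(z):=B_r(a)\times(b-r^2,b),\qquad P_r(z):=B_r(a)\times(b-r^2,b+r^2),\\
u_{z,r}(x,t):=r^{2\beta}u(a+rx,b+r^2t).
\end{gathered}
\]
The center is omitted when it is the origin. Solutions are extended by zero outside their spatial domain. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Finally, $\la X\ra:=(1+|X|^2)^{1/2}$.

\section{Weighted energy}\label{sec:energy}

In Sections \ref{sec:energy}--\ref{sec:proof}, $u$ is a fixed solution as in Theorem \ref{th:main}, and constants may depend on $n$, $p$, $\Omega$ and $u$. By Schauder estimates, $u$, $\nabla u$, $\nabla^2u$ and $u_t$ are bounded in $\Omega\times I$ for every compact $I\subset(0,T)$. Since $u\in C(I;L^{q_c})$, it follows that $u$ and $\nabla u$ tend to zero as $|x|\to\infty$, uniformly in $t\in I$.

\subsection{Quasi-monotonicity}
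For $z=(a,b)\in\overline\Omega\times[T/2,T]$, put
\[
w(y,s):=(b-t)^\beta u(a+\sqrt{b-t}\,y,t),\qquad s:=-\log(b-t).
\]
In $\Omega(s):=e^{s/2}(\Omega-a)$ we have
\[
\Delta w+f(w)=h:=w_s+\tfrac12y\cdot\nabla w+\beta w=(b-t)^{\beta+1}u_t.
\]
With integrals over $\Omega(s)$, define
\begin{align*}
E_z(s)&:=\int\Big(\frac{|\nabla w|^2}2+\frac{\beta w^2}2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dy,\qquad D_z(s):=\int w_s^2\rho\,dy,\\
F_z(s)&:=\int(|\nabla w|^2+w^2+|w|^{p+1})\rho\,dy,\\
G_z(s)&:=\int(|\nabla w|^2+w^2+|w|^{p+1}+h^2)e^{-|y|^2/16}dy.
\end{align*}
Let $\nu$ be the outward unit normal. The identities of Giga and Kohn \cite[Proposition 2.1]{GK} read
\begin{gather}
E_z'+D_z=-\frac14\int_{\partial\Omega(s)}(y\cdot\nu)|\nabla w|^2\rho\,dS,\label{eq:GK1}\\
2E_z=\frac{p-1}{p+1}\int|w|^{p+1}\rho\,dy-\int ww_s\rho\,dy.\label{eq:GK2}
\end{gather}
A quasi-monotonicity formula in non-convex domains was established by Miura, Takahashi and Zhanpeisov \cite{MTZh}. We include a proof of the version that we need.

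\begin{proposition}\label{pro:mono}
There are $M>0$ and $s_0\ge0$ with $e^{-s_0}\le T/4$ such that, for $z=(a,b)\in\overline\Omega\times[T/2,T]$ and $s\ge s_1\ge s_0$,
\begin{gather}
\int_s^{s+1}G_z+\int_{s_0}^\infty D_z\le M,\label{eq:apriori}\\
\int_s^{s+1}F_z\le M\big(|E_z(s_1)|+e^{-s_1/2}\big)\quad\text{if }b<T.\label{eq:small}
\end{gather}
\end{proposition}

\begin{proof}
By Fatou's lemma we may assume $b<T$. In this proof $C$ depends only on $n$, $p$ and $\Omega$. From \eqref{eq:GK2} and the definition of $E_z$ we get $F_z\le C(|E_z|+F_z^{1/2}D_z^{1/2})$, and so
\begin{equation}\label{eq:FED}
F_z\le C(|E_z|+D_z).
\end{equation}

The uniform regularity of $\Omega$ gives $y\cdot\nu\ge-Ce^{-s/2}|y|^2$ on $\partial\Omega(s)$. For $s\ge0$ it also gives a vector field $N$ with $|N|+|\nabla N|\le C$ and $N\cdot\nu\ge1$ on $\partial\Omega(s)$. We multiply $\Delta w+f(w)=h$ by $X\cdot\nabla w$, where $X:=e^{-|y|^2/8}N$, and find
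\begin{multline*}
\frac12\int_{\partial\Omega(s)}|\nabla w|^2X\cdot\nu\,dS\\
=\int\Big(hX\cdot\nabla w+\nabla X(\nabla w,\nabla w)-\Big(\frac{|\nabla w|^2}2-\frac{|w|^{p+1}}{p+1}\Big)\dv X\Big)dy\le CG_z.
\end{multline*}
Thus \eqref{eq:GK1} implies $E_z'+D_z\le Ce^{-s/2}G_z$.

Let $A_b$ be the supremum of $\int_s^{s+1}G_{(a,b)}$ over $a\in\overline\Omega$ and $s\ge s_0$. Since $b<T$, we have $A_b<\infty$ and $E_z(s)\to0$ as $s\to\infty$. Integrating over $(s_1,s)$, $(s,\infty)$ and $(s_1,\infty)$, we obtain
\begin{equation}\label{eq:ED}
|E_z(s)|+\int_{s_1}^\infty D_z\le2|E_z(s_1)|+Ce^{-s_1/2}A_b.
\end{equation}
As a function of $(x,t)$, the density $|\nabla w|^2+w^2+|w|^{p+1}+h^2$ does not depend on $a$. We cover $\Omega$ by balls of radius $e^{-s/2}$, centered in $\Omega$ and of bounded overlap. Together with \eqref{eq:FED} and \eqref{eq:ED}, this gives
\[
A_b\le C\sup_{a,\,s\ge s_0}\int_s^{s+1}(F_{(a,b)}+D_{(a,b)})\le C\sup_a|E_{(a,b)}(s_0)|+Ce^{-s_0/2}A_b.
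\]
Fix $s_0$ so large that the last term can be absorbed. The quantity $E_{(a,b)}(s_0)$ involves only times in $[T/4,T-e^{-s_0}]$. Hence $A_b$ is bounded independently of $b$, and \eqref{eq:FED} and \eqref{eq:ED} give the result.
\end{proof}

The next two lemmas are variants of the usual $\eps$-regularity theorem. Compare \cite{BMT,CDZ,MT1} and, for the point selection, \cite[Proposition 2.4]{MTZ}.

\begin{lemma}\label{lem:pick}
For each $\delta>0$ there is $c_\delta>0$ with the following property. Let $z_0\in\Omega\times[3T/4,T)$, $0<r\le e^{-s_0/2}$ and $|u(z_0)|\ge\delta r^{-2\beta}$. Then some $z\in\overline{Q_r(z_0)}\cap(\Omega\times\R)$ satisfies
\[
|E_z(s)|+e^{-s/2}\ge c_\delta\quad\text{for }s_0\le s\le-2\log r.
\]
\end{lemma}

\begin{proof}
Put $\|(x,t)\|:=\max\{|x|,|t|^{1/2}\}$, and let $z$ be a maximum point of $(r-\|z-z_0\|)^{2\beta}|u(z)|$ in $\overline{Q_r(z_0)}$. The maximum is at least $\delta$. Hence $(2\ell)^{2\beta}|u(z)|=\delta$ for some $\ell\le(r-\|z-z_0\|)/2$. Then $|u_{z,\ell}|\le\delta$ in $Q_1$ and $|u_{z,\ell}(0,0)|=4^{-\beta}\delta$. By the H\"older estimate up to the boundary, $|u_{z,\ell}|\ge4^{-\beta}\delta/2$ in $Q_c$ for some $c=c(\delta)\in(0,1)$. So $\int_{s'}^{s'+1}F_z\ge c'(\delta)>0$ for $s'=-2\log(c\ell)$, and we apply \eqref{eq:small}.
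\end{proof}

\subsection{Blow-up sequences}
A \emph{blow-up sequence} is a sequence
\[
u_j=u_{(a_j,b_j),r_j},\qquad a_j\in\R^n,\quad b_j\le T,\quad b_j\to T,\quad r_j\to0.
\]
The function $u_j$ is defined for $t<T_j:=(T-b_j)/r_j^2$. Pointwise bounds and uniform convergence always refer to such $t$. If $z\in\R^n\times(-\infty,0]$ and $r>0$, then $(u_j)_{z,r}$ is again a blow-up sequence. By \eqref{eq:apriori},
\begin{equation}\label{eq:Morrey}
\int_{t_0-4r^2}^{t_0-r^2}\int_{B_r(x_0)}\Big(|\nabla u_j|^2+|u_j|^{p+1}+\frac{u_j^2}{r^2}+r^2|\partial_tu_j|^2\Big)dxdt\le Cr^{n+2-m}.
\end{equation}
Here $C$ is a fixed constant. Given $R>0$, the estimate holds for all large $j$, all $x_0\in\R^n$, $-R\le t_0\le0$ and $0<r\le R$.

Along a subsequence, the domains $\Omega_j:=r_j^{-1}(\Omega-a_j)$ converge locally in $C^2$ to a set $H$, which is $\R^n$, an open half-space or empty. By \eqref{eq:Morrey}, we may also assume that $u_j$ converges to some $v$ weakly in $H^1_\loc\cap L^{p+1}_\loc$ and strongly in $L^2_\loc$ on $\R^n\times(-\infty,0)$. The bound on $\partial_tu_j$ gives $u_j(\cdot,t)\to v(\cdot,t)$ in $L^2_\loc$ for every $t<0$. We call $v$ a \emph{blow-up limit}.

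The limit vanishes outside $H$, solves the equation in $H\times(-\infty,0)$ in the sense of distributions, and satisfies \eqref{eq:Morrey}. For $x_1\in\overline H$, the bound on $D_z$ and lower semicontinuity give
\begin{equation}\label{eq:diss}
\int_{-\infty}^0\int_{\R^n}|t|^{2\beta-1-\frac n2}\Big|\beta v+\frac{x-x_1}2\cdot\nabla v+tv_t\Big|^2e^{-\frac{|x-x_1|^2}{4|t|}}dxdt\le M.
\end{equation}
We say that $v$ is \emph{self-similar} if $\beta v+\frac12x\cdot\nabla v+tv_t=0$. In that case $v=|t|^{-\beta}V(x/\sqrt{|t|})$ with the profile $V:=v(\cdot,-1)$.

\begin{lemma}\label{lem:forward}
Let $\{u_j\}$ be a blow-up sequence and $t_1<t_2<0$. Assume that $u_j\to0$ in $L^2(B_R\times(t_1,t_2))$ for all $R$. Assume also that for each $\eta>0$ there is an open interval $I\subset(t_1,t_2)$ with
\[
\limsup_{j\to\infty}\frac1{|I|}\int_I\int_{B_R}|u_j|^{p+1}dxdt\le\eta\quad\text{for all }R.
\]
Then $u_j\to0$ locally uniformly in $\R^n\times(t_2,\infty)$. In particular, this holds if $u_j\to0$ in $L^{p+1}(B_R\times(t_1,t_2))$ for all $R$.
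\end{lemma}

\begin{proof}
Suppose not, and apply Lemma \ref{lem:pick} with radii $rr_j$ for a small fixed $r$. Along a subsequence we find centers $z_j$ which, in the rescaled variables, stay in a compact subset of $\{t>t_2\}$. They satisfy $|E_{z_j}|\ge c>0$ at all times corresponding to $t\in(t_1,t_2)$. On the other hand, \eqref{eq:GK2} gives
\[
|E_{z_j}|\le\int|w|^{p+1}\rho\,dy+\Big(\int w^2\rho\,dy\Big)^{1/2}D_{z_j}^{1/2}.
\]
We average over $t\in I$. By \eqref{eq:Morrey}, the contribution of $|x|>R$ tends to zero as $R\to\infty$, uniformly in $j$. So the average of the last term tends to zero by \eqref{eq:apriori}, and we obtain $c\le C\eta$ with $C$ independent of $\eta$. This is impossible for small $\eta$.
\end{proof}

It follows that there is $K_1>1$ such that every blow-up sequence satisfies
\begin{equation}\label{eq:K1}
\limsup_{j\to\infty}\int_{-2}^{-1}\int_{B_{K_1}}|u_j|^{p+1}<\frac1{K_1}\quad\Longrightarrow\quad|u_j|\le1\text{ in }P_{1/2}\text{ for large }j.
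\end{equation}
Indeed, otherwise we choose, for each integer $K_1$, a sufficiently late term of a counterexample. The resulting diagonal sequence contradicts Lemma \ref{lem:forward}.

We shall use twice the following form of the rigidity argument in \cite{MT1}.

\begin{lemma}\label{lem:rigid}
Let $v$ be a self-similar blow-up limit with profile $V$. Assume:
\begin{itemize}
\item[(a)] For some half-space $H'\subset H$, $v$ is bounded in $H'\times(-1/2,0)$ and $v(\cdot,t)\to0$ in $L^2_\loc(H')$ as $t\to0$.
\item[(b)] $V\in L^\infty_\loc(H\setminus\Sigma)$ for a relatively closed set $\Sigma$ with $\mathcal H^{n-1}(\Sigma)=0$.
\end{itemize}
Then $v=0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{ESS}, a bounded $W^{2,1}_{2,\loc}$ function which satisfies $|v_t-\Delta v|\le C|v|$ in a half-space and vanishes at the final time is identically zero. No boundary condition is required. By (a) and interior regularity, this applies in a smaller half-space. Hence $V$ vanishes in an open subset of $H$. The set $H\setminus\Sigma$ is open and connected, and there $V$ is a $C^2$ solution of $\Delta V-\frac12y\cdot\nabla V-\beta V+f(V)=0$. Unique continuation \cite{Ar} gives $V=0$.
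\end{proof}

\section{$\eps$-regularity at a single time}\label{sec:eps}

The goal of this section is the following criterion.

\begin{theorem}\label{th:eps}
Assume $m\notin\N$. There is $\eps_0>0$ such that, if $a\in\overline\Omega$, $T/2\le b<T$, $0<r\le\eps_0$ and
\begin{equation}\label{eq:slice}
r^{m-n}\int_{B_r(a)}|u(x,b)|^{p+1}dx\le\eps_0,
\end{equation}
then $|u|\le(\eps_0r)^{-2\beta}$ in $P_{\eps_0r}(a,b)\cap\{t<T\}$.
\end{theorem}

\subsection{Absence of defect measures}

\begin{lemma}\label{lem:defect}
Assume $m\notin\N$. If a blow-up sequence tends to zero in $L^2_\loc(\R^n\times(-\infty,0))$, then it tends to zero locally uniformly in $\R^n\times\R$.
\end{lemma}

\begin{proof}
Along a subsequence, $\Omega_j\to H$, and $|u_j|^{p+1}\rightharpoonup\mu$ and $|\partial_tu_j|^2\rightharpoonup\sigma$ as measures on $\R^n\times(-\infty,0)$. By Lemma \ref{lem:forward}, it suffices to show that $\mu=0$. Suppose that $\mu\ne0$.

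For every test function $\varphi$,
\[
\iint(|\nabla u_j|^2-|u_j|^{p+1})\varphi=\frac12\iint u_j^2(\varphi_t+\Delta\varphi)\to0.
\]
Hence $e_j:=\frac12|\nabla u_j|^2-\frac1{p+1}|u_j|^{p+1}\rightharpoonup\mu/m$. We may also assume
\[
\nabla u_j\otimes\nabla u_j\rightharpoonup A\mu,\qquad\partial_tu_j\nabla u_j\rightharpoonup g\mu.
\]
Here $A$ is symmetric and nonnegative with trace $1$, and $g\in L^2_\loc(\mu)$ by the Cauchy--Schwarz inequality. In $\Omega_j$ we have
\[
\partial_te_j=\dv(\partial_tu_j\nabla u_j)-|\partial_tu_j|^2,\qquad\dv(\nabla u_j\otimes\nabla u_j-e_jI)=\partial_tu_j\nabla u_j.
\]
If $H=\R^n$, we conclude that
\begin{equation}\label{eq:limitlaws}
m^{-1}\partial_t\mu=\dv(g\mu)-\sigma,\qquad\dv\big((A-m^{-1}I)\mu\big)=g\mu
\end{equation}
in $\R^n\times(-\infty,0)$.

Let $H$ be a half-space. The first identity still holds across $\partial H$, since $\partial_tu_j=0$ on $\partial\Omega_j$. The second holds when tested with a smooth field tangent to $\partial H$. Indeed, by flattening the boundary, such a field is a $C^1$ limit of fields tangent to $\partial\Omega_j$, and these produce no boundary term. We now add to each of $\mu$, $\sigma$, $A\mu$ and $g\mu$ its mirror image in $\partial H$. The sum of any field and its mirror image is tangent to $\partial H$. Hence the new objects satisfy \eqref{eq:limitlaws} in $\R^n\times(-\infty,0)$, and the new $A$ is again nonnegative with trace $1$.

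In both cases, for $z$ in a compact subset of $\supp\mu$ and small $r$,
\[
cr^{n+2-m}\le\mu(P_r(z))\le Cr^{n+2-m}.
\]
The upper bound is \eqref{eq:Morrey}. The lower bound follows from \eqref{eq:K1} by scaling, because the limit of $|u_j|^{p+1}$ vanishes in any open set where $u_j$ stays bounded. Both bounds survive the reflection. So $\mu$ is locally doubling for the parabolic metric, and the differentiation theorem applies. We choose a Lebesgue point $z\in\supp\mu$ of $A$ and $g$ at which $\sigma(P_r(z))/\mu(P_r(z))$ stays bounded as $r\to0$.

Dilate $\mu$ parabolically about $z$ by the factor $1/r$, and multiply by $r^{m-n-2}$. Along a sequence $r\to0$ we obtain a measure $\mu_*\ne0$ with $\mu_*(P_R)\le CR^{n+2-m}$ for all $R$. Under this dilation, $g$ and $\sigma$ in \eqref{eq:limitlaws} acquire the factors $r$ and $r^2$. Therefore
\[
\partial_t\mu_*=0,\qquad(A(z)-m^{-1}I)\nabla\mu_*=0.
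\]
Since $A(z)\ge0$ has trace $1$, the eigenvalue $1/m$ has multiplicity at most $\lfloor m\rfloor$. So $\mu_*$ is invariant under translations in time and in $n-\lfloor m\rfloor$ independent spatial directions. It follows that $\mu_*(P_R)\ge cR^{n+2-\lfloor m\rfloor}$ for large $R$. This contradicts the upper bound, as $\lfloor m\rfloor<m$.
\end{proof}

\begin{lemma}\label{lem:regpt}
Assume $m\notin\N$. Let $v$ be a blow-up limit and $z\in\R^n\times(-\infty,0]$. If $v_{z,\ell_k}\to0$ in $L^2_\loc(\R^n\times(-\infty,0))$ for some $\ell_k\to0$, then $v$ is bounded in $Q_r(z)$ for some $r>0$.
\end{lemma}

\begin{proof}
Let $u_j\to v$. If the conclusion fails, then for each $k$ we have $\sup_{Q_1}|(u_j)_{z,\ell_k}|\ge1$ for large $j$. A diagonal sequence contradicts Lemma \ref{lem:defect}.
\end{proof}

\subsection{Trace at the final time}
Let $\cV$ be the set of limits of those blow-up sequences for which $T_j>0$ and $u_j(\cdot,0)\to0$ in $L^{p+1}_\loc(\R^n)$. The bound \eqref{eq:Morrey} degenerates as $t\to0$, so a further estimate is needed to pass the final condition to the limit.

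\begin{lemma}\label{lem:trace}
If $v\in\cV$, then $v(\cdot,t)\to0$ in $L^2_\loc(\R^n)$ as $t\to0$.
\end{lemma}

\begin{proof}
By translation, it suffices to bound $\iint_{Q_1}|\partial_tu_j|^2$ for large $j$. We shall fix $\eta>0$ and $K>1$ depending only on $n$ and $p$. Take $j$ so large that $\int_{B_{2K}}|u_j(x,0)|^{p+1}dx\le1$, and drop the index $j$. Below, $C$ may depend on $K$, while $C_0$ and $C_1$ depend only on $n$ and $p$.

Let $0<r\le1$ and $B_{Kr}(x_0)\subset B_{2K}$. Set
\[
\phi:=(e^{-\eta|x-x_0|/r}-e^{-\eta K})_+,\qquad\cE(t):=\int\Big(\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}\Big)\phi^2dx.
\]
Testing the equation with $u_t\phi^2$ and with $u\phi^2$ gives
\begin{gather}
\cE'+\frac12\int u_t^2\phi^2\le2\int|\nabla u|^2|\nabla\phi|^2,\label{eq:loc1}\\
\frac{p-1}2\int|\nabla u|^2\phi^2=(p+1)\cE+\int uu_t\phi^2+2\int u\phi\nabla u\cdot\nabla\phi.\label{eq:loc2}
\end{gather}
We have $\cE(0)\ge-1$. By \eqref{eq:Morrey}, $\cE(t_*)\le C$ for some $t_*\in(-4r^2,-r^2)$. Take time integrals and suprema over $(t_*,0)$, and put $Y:=\iint|\nabla u|^2|\nabla\phi|^2$. From \eqref{eq:loc1} we get
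\[
\sup\cE_++\iint u_t^2\phi^2\le C+6Y,\qquad\sup\int u^2\phi^2\le C+8r^2\iint u_t^2\phi^2,
\]
where the second bound follows by integrating $u_t$ backward from $t=0$. We insert these into \eqref{eq:loc2} and use Young's inequality to obtain
\[
\iint(|\nabla u|^2+r^2u_t^2)\phi^2\le C+C_0r^2Y.
\]

In $B_{Kr}(x_0)$ we have $r^2|\nabla\phi|^2\le2\eta^2(\phi^2+e^{-2\eta K})$. Choose $\eta$ with $4C_0\eta^2=1$, and absorb the term containing $\phi^2$. For large $K$ we have $\phi\ge e^{-\eta}/2$ in $B_r(x_0)$. Put
\[
J(x,r):=\iint_{Q_r(x,0)}(|\nabla u|^2+r^2u_t^2).
\]
Using \eqref{eq:Morrey} for $t<-r^2/4$ and a covering for $t>-r^2/4$, we arrive at
\[
J(x_0,r)\le C+C_1K^ne^{-2\eta K}\sup_{|x-x_0|\le Kr}J(x,r/2).
\]
Fix $K$ with $C_1K^ne^{-2\eta K}\le1/2$, and iterate from $(x_0,r)=(0,1)$. All balls that occur lie in $B_{2K}$. For fixed $j$ the function $J$ is bounded, because $T_j>0$. Hence $J(0,1)\le2C$.
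\end{proof}

\subsection{Dimension reduction}

\begin{proposition}\label{pro:liouville}
Assume $m\notin\N$. Then every self-similar $v\in\cV$ is zero.
\end{proposition}

\begin{proof}
Otherwise, choose a nonzero self-similar $v\in\cV$ for which the space $\Pi:=\{\xi\in\R^n;\ \xi\cdot\nabla v=0\}$ has the largest possible dimension. We check the hypotheses of Lemma \ref{lem:rigid}.

We claim that $v$ is bounded near $(x_1,0)$ for each $x_1\notin\Pi$. This is clear if $x_1\notin\overline H$, so let $x_1\in\overline H$. By \eqref{eq:Morrey}, the functions $v_k:=v_{(x_1,0),\ell_k}$ converge in $L^2_\loc$ to some $v'$ for a suitable sequence $\ell_k\to0$. A diagonal argument gives $v'\in\cV$, and \eqref{eq:diss} shows that $v'$ is self-similar. The self-similarity of $v$ implies
\[
x_1\cdot\nabla v_k=-\ell_k(2\beta v_k+x\cdot\nabla v_k+2t\partial_tv_k)\to0.
\]
So $v'$ is invariant along $\Pi+\R x_1$, and $v'=0$ by maximality. The claim follows from Lemma \ref{lem:regpt}.

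If $\Pi=\R^n$, then $v=c|t|^{-\beta}$ with $c\ne0$, contrary to Lemma \ref{lem:trace}. Thus $\Pi\ne\R^n$. We apply the claim on the unit sphere of $\Pi^\perp$, which is compact, and use the invariances of $v$. This gives
\[
|v(x,t)|\le C\dist(x,\Pi)^{-2\beta}\quad\text{if }\dist(x,\Pi)\ge C\sqrt{|t|}.
\]
If $H=\R^n$, let $e$ be any unit vector in $\Pi^\perp$. If $H$ is a half-space, let $e$ be its inner normal. Then again $e\in\Pi^\perp$, because $v$ is nonzero and vanishes outside $H$. By Lemma \ref{lem:trace}, condition (a) holds for $H'=\{x\cdot e>R\}$ with large $R$.

Let $\Sigma$ be the set of points of $H$ near which the profile $V$ is not bounded. Suppose that $r^{m-n}\int_{B_r(y)}|V|^{p+1}\to0$ as $r\to0$. By self-similarity, $v_{(y,-1),r}\to0$ in $L^{p+1}_\loc$, and so $y\notin\Sigma$ by Lemma \ref{lem:regpt}. Since $|V|^{p+1}\in L^1_\loc$, this density condition holds outside a set of zero $\mathcal H^{n-m}$ measure. As $m>2$, condition (b) holds. Lemma \ref{lem:rigid} now gives the contradiction $v=0$.
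\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eps}]
Suppose that the statement with $\eps_0=1/j$ fails at $z_j=(a_j,b_j)$ with radius $R_j\le1/j$. Then $b_j\to T$. Let $L_j:=\lfloor(\log j)^{1/3}\rfloor$, and consider $L_j$ consecutive intervals of length $2L_j$ starting at $s=-2\log R_j$. By \eqref{eq:apriori}, the integral of $D_{z_j}$ over one of them is at most $M/L_j$. Write its midpoint as $-2\log r_j$, so that
\[
e^{L_j/2}\le R_j/r_j\le e^{L_j^2}=j^{o(1)}.
\]
Every limit of $u_j:=u_{z_j,r_j}$ is then self-similar. It belongs to $\cV$, since
\[
\int_{B_{R_j/r_j}}|u_j(x,0)|^{p+1}dx\le(R_j/r_j)^{n-m}j^{-1}\to0.
\]
By Proposition \ref{pro:liouville} and Lemma \ref{lem:defect}, $|u|\le r_j^{-2\beta}$ in $P_{r_j}(z_j)\cap\{t<T\}$ for large $j$. As $r_j\ge R_j/j$, this contradicts the choice of $z_j$ and $R_j$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

A point $a\in\overline\Omega$ is a blow-up point if $u$ is unbounded in $Q_r(a,T)$ for all small $r$. We deduce Theorem \ref{th:main} from the following result.

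\begin{theorem}[Localized statement]\label{th:local}
Let $u$ be as in Theorem \ref{th:main}.
\begin{itemize}
\item[(i)] If $a$ is a blow-up point and $R>0$, then $\int_{B_R(a)}|u(x,t)|^{q_c}dx\to\infty$ as $t\to T$.
\item[(ii)] Assume $m\notin\N$. There is $C>0$ such that, for $a\in\overline\Omega$, $0<R\le\eps_0$ and $T/2\le t<T$,
\[
|u(a,t)|\le CR^{-2\beta}\exp\Big(C\int_{B_R(a)}|u(x,t)|^{q_c}dx\Big).
\]
If $a$ is a blow-up point, then also
\[
\int_{B_R(a)}|u(x,t)|^{q_c}dx\ge\frac1C\log\frac{\eps_0^2R^2}{T-t}.
\]
\end{itemize}
\end{theorem}

\subsection{Summation over scales}

\begin{proof}[Proof of Theorem \ref{th:local} (ii)]
Suppose that \eqref{eq:slice} with $b=t$ fails for all $r\in(\ell,R]$. Let $g_i$ be the $(p+1)$-th power of the $L^{q_c}$ norm of $u(\cdot,t)$ on the annulus $\{2^{-i-1}R\le|x-a|<2^{-i}R\}$. By H\"older's inequality on each annulus,
\[
\eps_0\le C\sum_{i\ge k}2^{-(n-m)(i-k)}g_i\quad\text{whenever }k\ge0\text{ and }2^{-k}R>\ell.
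\]
Since $n>m$, Young's convolution inequality for sequences, with exponent $q_c/(p+1)$, gives
\[
\log\frac R\ell\le C\sum_{i\ge0}g_i^{q_c/(p+1)}=C\int_{B_R(a)}|u(x,t)|^{q_c}dx.
\]
By Theorem \ref{th:eps}, we may take $\ell=\eps_0^{-1}|u(a,t)|^{-1/(2\beta)}$ if $u(a,t)\ne0$. We may take $\ell=\eps_0^{-1}\sqrt{T-t}$ if $a$ is a blow-up point.
\end{proof}

\subsection{Divergence for all supercritical exponents}
Here $m$ may be an integer. In place of Lemma \ref{lem:defect}, we use a local smoothing property of $L^{q_c}$.

\begin{lemma}\label{lem:smooth}
There is $K_2>1$ such that every blow-up sequence with
\[
\limsup_{j\to\infty}\int_{B_{K_2}}|u_j(x,-1)|^{q_c}dx<\frac1{K_2}
\]
satisfies $|u_j|\le1$ in $B_1\times(-1/2,0)$ for large $j$.
\end{lemma}

\begin{proof}
By the diagonal argument used for \eqref{eq:K1}, we may assume that $\int_{B_{R_j}}|u_j(x,-1)|^{q_c}dx\to0$ for some $R_j\to\infty$. Set
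\[
\Theta_j(x,r):=\sup_{-1\le t\le-1+r^2}\int_{B_r(x)}|u_j(\cdot,t)|^{q_c}\qquad\big(0<r\le\tfrac12,\ |x|\le R_j(1-r)\big).
\]
By Lemma \ref{lem:forward}, it suffices to show that $\sup\Theta_j\to0$. Suppose not, and fix a small $\eta>0$. For fixed $j$, $\Theta_j$ is continuous and tends to zero with $r$. So, along a subsequence, there is a smallest radius $\ell_j>0$ at which $\Theta_j(x_j,\ell_j)=\eta$ for some admissible $x_j$.

The blow-up sequence $\tilde u_j:=(u_j)_{(x_j,-1+\ell_j^2),\ell_j}$ satisfies $\int_{B_{R_j}}|\tilde u_j(\cdot,-1)|^{q_c}\to0$ and
\begin{gather}
\sup_{-1\le t\le0}\int_{B_1}|\tilde u_j|^{q_c}=\eta,\label{eq:sat}\\
\int_{B_{1/2}(x)}|\tilde u_j(\cdot,t)|^{q_c}\le\eta\quad\text{for }|x|\le R_j/2,\ -1\le t\le-3/4.\label{eq:uloc}
\end{gather}
Put $g:=|\tilde u_j|^{q_c/2}$ and $\phi:=(e^{-|x|}-e^{-R_j/2})_+$. For $-1\le t\le-3/4$, the equation gives
\begin{align*}
\frac d{dt}\int g^2\phi^2+c\int|\nabla(g\phi)|^2&\le C\int g^2|\nabla\phi|^2+C\int|\tilde u_j|^{p-1}g^2\phi^2\\
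&\le C\int g^2\phi^2+CR_j^ne^{-R_j}+C\eta^{2/n}\|g\phi\|_{H^1}^2.
\end{align*}
In the last step we used \eqref{eq:uloc} with the H\"older and Sobolev inequalities on balls of radius $1/2$. For small $\eta$, Gronwall's inequality shows that $\int g^2\phi^2\to0$ uniformly on $[-1,-3/4]$. By Lemma \ref{lem:forward}, $\tilde u_j\to0$ uniformly in $B_1\times[-3/4,0]$. These two facts contradict \eqref{eq:sat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local} (i)]
Suppose that the integral is bounded along some $t_j\to T$. Set $u_j:=u_{(a,T),r_j}$ with $r_j^2:=T-t_j$. Along a subsequence, $u_j$ has a blow-up limit $v$, which is self-similar by \eqref{eq:apriori}. Its profile $V$ lies in $L^{q_c}(\R^n)$. We may also assume that $|u_j(\cdot,-1)|^{q_c}$ converges vaguely to a finite measure $\omega$.

Write $K:=K_2$ and $I_r:=(-1+r^2/2,-1+r^2)$. By Lemma \ref{lem:smooth}, for $0<r\le1$,
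\begin{equation}\label{eq:good}
\omega\big(\overline{B_{Kr}(x)}\big)<1/K\quad\Longrightarrow\quad|u_j|\le r^{-2\beta}\text{ in }B_r(x)\times I_r\text{ for large }j.
\end{equation}
The set $\Sigma:=\{x;\ \omega(\{x\})\ge1/(2K)\}$ is finite. If $r$ is small, the hypothesis of \eqref{eq:good} holds whenever $\dist(x,\Sigma)>Kr$. By self-similarity, $V$ is then locally bounded outside $\Sigma$. The hypothesis also holds for $r=1$ and large $|x|$. Moreover, $v(\cdot,t)\to0$ in $L^{q_c}(\{|x|>1\})$ as $t\to0$, since $V\in L^{q_c}$. Lemma \ref{lem:rigid} gives $v=0$.

For small $r$, \eqref{eq:good} now shows that $u_j\to0$ in $L^{p+1}$ on bounded subsets of $\{\dist(x,\Sigma)\ge2Kr\}\times I_r$. Near $\Sigma$ we use \eqref{eq:Morrey}. Thus
\[
\limsup_{j\to\infty}\frac1{|I_r|}\int_{I_r}\int_{B_{R'}}|u_j|^{p+1}\le Cr^{n-m}\quad\text{for all }R'.
\]
By Lemma \ref{lem:forward}, $u_j$ is bounded in $Q_{1/2}$ for large $j$. So $a$ is not a blow-up point, a contradiction.
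\end{proof}

\subsection{Completion of proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Theorem \ref{th:local}, it remains to show that a blow-up point exists. Take $(x_k,t_k)$ with $t_k\to T$ and $|u(x_k,t_k)|\to\infty$, and suppose that $|x_k|\to\infty$. Let $c_1$ be the constant of Lemma \ref{lem:pick} for $\delta=1$, and fix $s_1\ge s_0$ with $r:=e^{-s_1/2}<c_1/2$. For large $k$, that lemma gives $z_k\in\overline{Q_r(x_k,t_k)}$ with $|E_{z_k}(s_1)|\ge c_1/2$. But $u$ and $\nabla u$ are bounded and decay at spatial infinity, uniformly for $T/4\le t\le T-e^{-s_1}$. Hence $E_{z_k}(s_1)\to0$, a contradiction. So $\{x_k\}$ has an accumulation point, which is a blow-up point.
\end{proof}

\section{A solution with slower growth}\label{sec:counter}

In this section $n=6$ and $f(w)=|w|^{4/3}w$, and the notation is independent of Sections \ref{sec:energy}--\ref{sec:proof}. We construct a solution of
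\begin{equation}\label{eq:w}
w_s=\cL w+f(w),\qquad\cL:=\Delta-\tfrac12y\cdot\nabla-\tfrac34,
\end{equation}
in $\R^6\times[s_0,\infty)$. The operator $\cL$ is symmetric for $\la g,h\ra:=\int gh\rho\,dy$. The symbol $o(\cdot)$ refers to $s_0\to\infty$, uniformly in $s\ge s_0$ and in all other parameters.

\subsection{The profile}
We identify $X\in\R^5$ with $(X_1,X_2+iX_3,X_4+iX_5)\in\R\times\C^2$, and put
\[
\Lambda:=\tfrac32+X\cdot\nabla,\qquad J':=X_2\partial_3-X_3\partial_2,\qquad J:=X_4\partial_5-X_5\partial_4.
\]
Part (a) of the next statement is due to del Pino, Musso, Pacard and Pistoia \cite{dPMPP}, and part (b) to Musso and Wei \cite{MW}. Both are summarized in \cite[Section 1 and Subsection 2.1]{dPMWZg}. We have relabeled the coordinates.

\begin{proposition}\label{pro:U}
There are an integer $k\ge2$ and a classical solution $U$ of $\Delta U+f(U)=0$ in $\R^5$ with the following properties.
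\begin{itemize}
\item[(a)] $U$ is even in each of $X_1,X_2,X_3,X_5$, and invariant under the rotation by $2\pi/k$ of the $(X_4,X_5)$-plane. Moreover, $U(X)=|X|^{-3}U(X/|X|^2)$ and $c_U:=U(0)>0$.
\item[(b)] Let $L:=\Delta+f'(U)$. The solutions of $L\psi=0$ with $\psi=O(\la X\ra^{-3})$ are spanned by the $15$ linearly independent functions
\[
\Lambda U,\quad\partial_1U,\dots,\partial_5U,\quad JU,\quad X_i\partial_lU-X_l\partial_iU,\quad|X|^2\partial_lU-2X_l\Lambda U,
\]
where $i=1,2,3$ and $l=4,5$.
\end{itemize}
\end{proposition}

Since $f\in C^{2+1/3}_\loc$, we have $U\in C^4$. The Kelvin invariance gives
\begin{equation}\label{eq:Uasy}
\nabla^l(U-c_U|X|^{-3})=O(|X|^{-4-l})\quad(|X|\ge1,\ l\le4),\qquad\int f(U)=3|S^4|c_U.
\end{equation}
For $i<j\le3$, the function $X_i\partial_jU-X_j\partial_iU$ lies in the kernel of $L$ and is odd in both $X_i$ and $X_j$. Each function in (b) is even in one of these two variables. Hence it vanishes, and $U$ is radial in $(X_1,X_2,X_3)$.

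We call a function on $\R^5$ \emph{symmetric} if it is invariant under the rotation in (a) and under complex conjugation. Averaging the list in (b), we see that the symmetric part of the kernel is spanned by the mutually $L^2$-orthogonal functions
\[
Z_0:=\Lambda U,\qquad Z_1:=\partial_1U,\qquad Z_2:=\partial_2U.
\]
As $f'(U)=O(\la X\ra^{-4})$, the operator $L$ has finitely many positive eigenvalues $e_1,\dots,e_{n_*}$ on symmetric $L^2$ functions. Their orthonormal eigenfunctions $Y_l$ decay exponentially with two derivatives, and are orthogonal to the $Z_i$. We fix symmetric functions $Z_i^*,Y_l^*\in C_0^\infty(\R^5)$ with
\[
\int Z_i^*Z_j=\delta_{ij},\qquad\int Y_l^*Z_i^*=0,\qquad\int Y_l^*Y_{l'}=\delta_{ll'}.
\]

\subsection{Two twisted tubes}
Write $y=(z_1,z_2,z_3)\in\C^3=\R^6$, and let $q$ be an integer to be fixed in Lemma \ref{lem:force}. Let $\Gamma$ be the group generated by complex conjugation and the maps
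\[
y\mapsto(e^{i\theta}z_1,e^{i\theta}z_2,e^{iq\theta}z_3)\quad(\theta\in\R),\qquad y\mapsto(z_1,z_2,e^{2\pi i/k}z_3).
\]
It commutes with the isometries
\[
\iota y:=(z_1,-z_2,z_3),\qquad O_dy:=(z_1\cos d+z_2\sin d,\,-z_1\sin d+z_2\cos d,\,z_3).
\]
Let $\cK$ be the vector field generating the rotations $O_d$. It commutes with $\cL$ and is antisymmetric for $\la\cdot,\cdot\ra$.

Our parameters are $\xi=(\xi_0,\xi_1,\xi_2)=(\mu,\sigma,d)$, and $D_i:=\partial/\partial\xi_i$. For $z_1=\varrho e^{i\theta}\ne0$, set
\[
x=(x_1,x'):=(\varrho-\sqrt2-\sigma,\ e^{-i\theta}z_2,\ e^{-iq\theta}z_3)\in\R\times\C^2.
\]
The $\Gamma$-invariant functions on $\{z_1\ne0\}$ are the symmetric functions of $x$. On them $\partial_\theta=-(J'+qJ)$, and so
\begin{equation}\label{eq:coord}
\begin{gathered}
\cL=\Delta_x+\cB,\qquad\cB:=\Big(\frac1\varrho-\frac\varrho2\Big)\partial_1-\frac{x'\cdot\nabla'}2-\frac34+\frac{(J'+qJ)^2}{\varrho^2},\\
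\cK=x_2\partial_1-\varrho\partial_2-\frac{x_3}\varrho(J'+qJ).
\end{gathered}
\end{equation}
After integration in $\theta$, the measure $\rho\,dy$ becomes $\omega\,dx$ with $\omega:=2\pi\varrho e^{-(\varrho^2+|x'|^2)/4}$. Let $\omega_0$ be the value of $\omega$ at $x=0$ and $\sigma=0$.

Fix a radial cut-off $0\le\chi\le1$, equal to $1$ for $|x|\le1/4$ and supported in $\{|x|<1/2\}$. Put $U_\mu(x):=\mu^{-3/2}U(x/\mu)$, $x^\pm(y):=x(O_{\pm d}y)$ and
\[
\begin{gathered}
W_\pm:=(\chi U_\mu)(x^\pm),\qquad W:=W_++W_-,\qquad R_\pm:=\cL W_\pm+f(W_\pm),\\
I:=f(W)-f(W_+)-f(W_-),\qquad R:=\cL W+f(W)=R_++R_-+I.
\end{gathered}
\]
These functions are $\Gamma$-invariant and supported in $B_2$ for small $\sigma$. We have $W_-=W_+\circ\iota$ and $D_2W_\pm=\pm\cK W_\pm$. The number $|x^\pm|$ is the distance from $y$ to the circle $C_\pm:=\{x^\pm=0\}$. Each point of $C_+$ has distance $2(\sqrt2+\sigma)\sin d$ from $C_-$.

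We work in the regime
\begin{equation}\label{eq:regime}
\lambda:=s^{-3/4},\qquad\mu\asymp\lambda,\qquad|\sigma|\lesssim\lambda,\qquad d\asymp\lambda^{1/3}.
\end{equation}
Define the weights
\[
\begin{gathered}
\delta_\pm:=\min\{1,\lambda+\dist(y,C_\pm)\},\qquad\delta:=\min\{\delta_+,\delta_-\},\\
h_0:=\lambda^{1/2}\delta^{-3},\qquad h_1=h_2:=\lambda^{3/2}\delta^{-4}\le h_0.
\end{gathered}
\]
We write $h_i^+$ when $\delta$ is replaced with $\delta_+$. Since $\delta_-\gtrsim d+\delta_+$ where $\delta_+\le\delta_-$,
\begin{equation}\label{eq:int}
\int_{B_2\cap\{\delta_+\le\delta_-\}}\delta_+^{-a}\delta_-^{-b}dy\lesssim d^{5-a-b}\quad\text{if }a<5<a+b.
\end{equation}
For $a=5$ and $b>0$, the same holds with an extra factor $|\log\lambda|$.

We have
\[
R_+=\cB(\chi U_\mu)+[\Delta_x,\chi]U_\mu+(\chi^{7/3}-\chi)f(U_\mu),\qquad\frac1\varrho-\frac\varrho2=-\sigma-x_1+O(\delta_+^2),
\]
where $x=x^+$. So $W_\pm$ and $R_\pm$ are $O(\lambda^{3/2}\delta_\pm^{-3})$ by \eqref{eq:Uasy}. In these bounds, $D_0$ costs a factor $\lambda^{-1}$, while $D_1$ and $D_2$ cost a factor $\delta_\pm^{-1}$. Where $\delta_+\le\delta_-$, we have $|I|\lesssim\lambda^{7/2}\delta_+^{-4}\delta_-^{-3}\lesssim\lambda^{3/2}\delta^{-3}$, and the same rule holds for one derivative of $I$. Therefore
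\begin{equation}\label{eq:bounds}
|W|+|R|\lesssim\lambda^{3/2}\delta^{-3},\qquad|D_iW|+|D_iR|+\lambda|D_iD_jW|\lesssim h_i.
\end{equation}
For $|x|\le1/2$, with $c_0=c_1:=1$ and $c_2:=\sqrt2$, we also have
\begin{equation}\label{eq:lead}
\begin{gathered}
D_iW_+=-c_i\mu^{-5/2}Z_i(x/\mu)+O(\delta_+h_i^+),\qquad\omega=\omega_0+O(\delta_+),\\
R_+=\cB_0U_\mu-\sigma\partial_1U_\mu+O(\lambda^{3/2}\delta_+^{-2}),
\end{gathered}
\end{equation}
where $\cB_0:=-x_1\partial_1-\frac12x'\cdot\nabla'-\frac34+\frac12q^2J^2$. Note that $\cB_0$ commutes with dilations.

\begin{lemma}\label{lem:force}
Fix $q$ sufficiently large. There are positive constants $g_0,g_1,g_2,A,B$, depending only on $U$ and $q$, such that in the regime \eqref{eq:regime}
\begin{equation}\label{eq:gram}
\la D_iW,D_jW\ra=g_i\delta_{ij}+\begin{cases}O(\lambda^{2/3})&\text{if }i=j=0,\\O(\lambda)&\text{otherwise,}\end{cases}
\end{equation}
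and
\begin{align*}
\la R,D_0W\ra&=-2A\mu+3B\mu^2d^{-3}+o(\lambda),\\
\la R,D_1W\ra&=g_1\sigma+o(\lambda),\\
\la R,D_2W\ra&=-3B\mu^3d^{-4}+o(\lambda^{5/3}).
\end{align*}
\end{lemma}

\begin{proof}
Put $g_i:=2\omega_0c_i^2\|Z_i\|_{L^2}^2$. By \eqref{eq:lead}, $\la D_iW_+,D_jW_+\ra=g_i\delta_{ij}/2+O(\lambda)$, with an extra factor $|\log\lambda|$ in the error if $i=j=0$. By \eqref{eq:int}, $\la D_iW_+,D_jW_-\ra$ is $O(\lambda/d)$ if $i=j=0$, and $O(\lambda^2/d^2)$ otherwise. This proves \eqref{eq:gram}.

By symmetry, $\la R,D_iW\ra=2\la R_++R_-+I,D_iW_+\ra$. We treat the three terms in turn. From \eqref{eq:lead} and parity in $X_1$,
\[
\la R_+,D_0W_+\ra=-A\mu+o(\lambda),\qquad\la R_+,D_1W_+\ra=g_1\sigma/2+o(\lambda),
\]
where $A:=\omega_0\int Z_0\cB_0U$. Since $J$ commutes with $\Lambda$,
\[
\int Z_0J^2U=-\int JU\,\Lambda(JU)=\|JU\|_{L^2}^2>0.
\]
The other terms of $A$ do not depend on $q$, so $A>0$ for large $q$. Moreover, rotation invariance gives the exact identity
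\[
\la R_+,D_2W_+\ra=\la\cL W_++f(W_+),\cK W_+\ra=0.
\]

By \eqref{eq:int}, $\la R_-,D_iW_+\ra$ is $O(\lambda^{5/3})$ for $i=0$ and $O(\lambda^{7/3})$ for $i=1,2$. These terms are negligible.

Next,
\[
|I-f'(W_+)W_-|\lesssim\begin{cases}\lambda^{7/2}\delta_+^{-1}\delta_-^{-6}&\text{if }\delta_+\le\delta_-,\\\lambda^{7/2}\delta_-^{-4}\delta_+^{-3}&\text{if }\delta_-\le\delta_+.\end{cases}
\]
By \eqref{eq:int}, the integral of this against $h_0^+$ is $O(\lambda^4d^{-5})=O(\lambda^{7/3})$. It remains to compute $\la D_i(f(W_+)),W_-\ra$. For $i=2$, this equals $\la f(W_+),D_2W_-\ra$ by the antisymmetry of $\cK$.

Both $f(W_+)$ and $\lambda D_i(f(W_+))$ are $O(\lambda^{7/2}\delta_+^{-7})$. Hence the region $\{\delta_+>\lambda^{2/3}\}$ contributes $O(\lambda^{5/3})$ for $i=0,1$, and $O(\lambda^{7/3})$ to $\la f(W_+),D_2W_-\ra$. In the remaining region, $x^-=(0,2\sqrt2d,0,0,0)+o(d)$. There \eqref{eq:Uasy} and \eqref{eq:coord} give
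\[
W_-=(c_U+o(1))\frac{\mu^{3/2}}{(2\sqrt2d)^3},\qquad D_2W_-=-\frac3{2d}(c_U+o(1))\frac{\mu^{3/2}}{(2\sqrt2d)^3}.
\]
Finally, $\int f(U_\mu)dx=3|S^4|c_U\mu^{3/2}$ and $\int\partial_1(f(U_\mu))dx=0$. Put $B:=3|S^4|\omega_0c_U^2(2\sqrt2)^{-3}$. For $i=0,1,2$, the quantities $\la D_i(f(W_+)),W_-\ra$ are then
\[
\tfrac32B\mu^2d^{-3}+o(\lambda),\qquad o(\lambda),\qquad-\tfrac32B\mu^3d^{-4}+o(\lambda^{5/3}).\qedhere
\]
\end{proof}

\subsection{Modulation}
We consider solutions of \eqref{eq:w} that are invariant under $\Gamma$ and $\iota$, and write $w=W+\phi$ with $\xi=\xi(s)$. For $|X|\le1/(2\mu)$, let $\psi(X,s)$ be the value of $\phi(\cdot,s)$ at the points where $x^+=\mu X$. It is a symmetric function. We impose
\begin{equation}\label{eq:orth}
\int\psi Z_i^*dX=0\qquad(i=0,1,2).
\end{equation}
Set $\kappa:=2A/(3B)$ and $\gamma:=12B\kappa^3/g_2$. Define $\tilde\xi=(\tilde\mu,\tilde\sigma,\tilde d)$, $\zeta$, $a_l$ and $\mathbf b$ by
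\[
\begin{gathered}
\tilde\xi_i:=\xi_i+\frac{\la\phi,D_iW\ra}{g_i},\qquad\zeta:=\frac{\tilde\mu}{\kappa\tilde d^3}-1,\qquad a_l:=\int\psi\,\chi(\mu X)Y_l\,dX,\\
\mathbf b:=(2\zeta,\ \tilde\sigma/\lambda,\ \lambda^{-2/5}a_1,\dots,\lambda^{-2/5}a_{n_*}).
\end{gathered}
\]

For $\mathbf p=(p',p'',p_1,\dots,p_{n_*})\in[-5/4,5/4]^{n_*+2}$, we prescribe at $s=s_0$
\begin{equation}\label{eq:data}
d=(\gamma s_0)^{-1/4},\quad\mu=\kappa d^3(1+p'/2),\quad\sigma=p''\lambda,\quad\psi=\lambda^{2/5}\sum_lp_lY_l^*.
\end{equation}
Here $\phi$ is extended to a neighborhood of $C_-$ by $\iota$, and by zero elsewhere. These data are $C^4$ with compact support, and the solution keeps their invariances. The bootstrap assumptions are
\begin{equation}\label{eq:boot}
\frac1{10}\le\frac{d^{-4}}{\gamma s}\le10,\quad\frac14\le\frac\mu{\kappa d^3}\le2,\quad|\sigma|\le2\lambda,\quad|\phi|\le\lambda^{7/6}\delta^{-5/6}.
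\end{equation}
They hold with room to spare at $s_0$, and they imply \eqref{eq:regime} and $|\psi|\le\lambda^{1/3}$.

Under \eqref{eq:boot} and for fixed $w$, the Jacobian of the left-hand side of \eqref{eq:orth} with respect to $\xi$ is $\mu^{-5/2}(c_i\delta_{ij}+o(1))$. This follows from \eqref{eq:lead}, once derivatives of $\psi$ are moved onto $Z_i^*$. So, as long as \eqref{eq:boot} holds, $w$ and its decomposition can be continued by the implicit function theorem. The parameters are $C^1$ in $s$, and everything depends continuously on $\mathbf p$.

The remainder satisfies
\begin{equation}\label{eq:phi}
\phi_s=\cL\phi+f'(W)\phi+N+R-\sum_i\dot\xi_iD_iW,
\end{equation}
where $N:=f(W+\phi)-f(W)-f'(W)\phi$. Under \eqref{eq:boot},
\begin{equation}\label{eq:N}
|N|\lesssim(|W|+|\phi|)^{1/3}\phi^2\lesssim\lambda^{8/3}\delta^{-8/3}\le\lambda^{3/2}\delta^{-3}.
\end{equation}

\begin{lemma}\label{lem:mod}
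As long as \eqref{eq:boot} holds, we have $|\tilde\xi-\xi|\lesssim\lambda^{5/3}$ and
\begin{equation}\label{eq:rough}
|\dot\xi|\lesssim\lambda^{1/2}\|\psi\|_{L^\infty(B_{K_0})}+\lambda\lesssim\lambda^{5/6},
\end{equation}
where $B_{K_0}$ contains the supports of the $Z_i^*$. Moreover,
\begin{equation}\label{eq:odes}
\begin{aligned}
g_0\dot\zeta&=2A\zeta(1+\zeta)+o(1),&\qquad\frac{d\tilde\sigma}{ds}&=\tilde\sigma+o(\lambda),\\
\frac d{ds}\tilde d^{-4}&=\gamma(1+\zeta)^3+o(1),&\mu^2\dot a_l&=e_la_l+O(\lambda^{1/2}).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
In the variable $X$, equation \eqref{eq:phi} becomes
\begin{equation}\label{eq:inner}
\mu^2\psi_s=L\psi+\mu^{-1/2}\sum_ic_i\dot\xi_iZ_i+\cP\psi+\cE.
\end{equation}
Here $\cP:=\mu^2\cB+\mu\dot\mu X\cdot\nabla_X+\mu\dot\sigma\partial_{X_1}-\mu^2\dot d\,\cK$. By \eqref{eq:coord}, its coefficients and their first two $X$-derivatives are $O((\lambda^2+\lambda|\dot\xi|)\la X\ra^2)$. The last term is
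\[
\cE:=\mu^2\Big((f'(W)-f'(U_\mu))\phi+N+R-\sum_i\dot\xi_i(D_iW+c_i\mu^{-5/2}Z_i)\Big).
\]
We have $\delta_-\la X\ra\gtrsim\delta_-+\delta_+\gtrsim d$, so $\delta_-^{-3}\lesssim\lambda^{-1}\la X\ra^3$. Together with \eqref{eq:bounds}, \eqref{eq:lead} and \eqref{eq:N}, this gives
\[
|\cE|\lesssim\lambda^{1/2}(1+|\dot\xi|)\la X\ra^3.
\]
Test \eqref{eq:inner} with $Z_i^*$, move all derivatives onto the test function, and use \eqref{eq:orth}. This yields \eqref{eq:rough}. Testing with $\chi(\mu X)Y_l$ yields the equation for $a_l$, since $Y_l$ decays exponentially and is orthogonal to each $Z_i$.

Next, $(\cL+f'(W))D_iW=D_iR$. Hence \eqref{eq:phi} gives
\begin{multline*}
\frac d{ds}\la\phi,D_iW\ra+\sum_j\la D_iW,D_jW\ra\dot\xi_j\\
=\la R,D_iW\ra+\la\phi,D_iR\ra+\la N,D_iW\ra+\sum_j\dot\xi_j\la\phi,D_iD_jW\ra.
\end{multline*}
By \eqref{eq:boot} and \eqref{eq:N},
\[
\int_{B_2}|\phi|h_0\lesssim\lambda^{5/3},\qquad\int_{B_2}|\phi|h_1\lesssim\lambda^{8/3},\qquad\int_{B_2}|N|h_0\lesssim\lambda^{5/2}.
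\]
Using \eqref{eq:bounds}, \eqref{eq:gram} and \eqref{eq:rough}, we obtain $|\tilde\xi-\xi|\lesssim\lambda^{5/3}$ and
\[
g_i\frac{d\tilde\xi_i}{ds}=\la R,D_iW\ra+\begin{cases}O(\lambda^{3/2})&\text{if }i=0,\\O(\lambda^{11/6})&\text{if }i=1,2.\end{cases}
\]
These errors are within those of Lemma \ref{lem:force}, where we may replace $\xi$ with $\tilde\xi$. Substituting $\tilde\mu=\kappa\tilde d^3(1+\zeta)$ gives the remaining equations.
\end{proof}

\begin{lemma}\label{lem:improve}
If \eqref{eq:boot} and $|\mathbf b|_\infty\le1$ hold on $[s_0,s_1]$, then $|\phi|\le o(1)\lambda^{7/6}\delta^{-5/6}$ on $[s_0,s_1]$, uniformly in $s_1$ and $\mathbf p$.
\end{lemma}

\begin{proof}
We first show that, for each fixed $K$,
\begin{equation}\label{eq:core}
\|\psi(\cdot,s)\|_{L^\infty(B_K)}=o(\lambda^{1/3}).
\end{equation}
Suppose that this fails at times $\hat s$ for a sequence of solutions with $s_0\to\infty$. For $\tau\le0$, set
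\[
\hat\psi(X,\tau):=\lambda(\hat s)^{-1/3}\psi(X,\hat s+\mu(\hat s)^2\tau).
\]
On bounded $\tau$-intervals, $\mu/\mu(\hat s)$ and $\lambda/\lambda(\hat s)$ tend to $1$, and $|\hat\psi|\le2$. On each compact set we eventually have $|\hat\psi|\le C\la X\ra^{-5/6}$ with a fixed $C$. Divide \eqref{eq:inner} by $\lambda(\hat s)^{1/3}$. The coefficients of the $Z_i$ are bounded by \eqref{eq:rough}, while those of $\cP$ and the last term tend to zero locally uniformly. If the rescaled initial time stays bounded, the initial value of $\hat\psi$ is $O(\lambda^{1/15})$ in $C^2$.

By parabolic estimates, a subsequence converges locally uniformly to a function which is nonzero at $\tau=0$. If the rescaled initial times have a finite limit, we extend this function by zero to earlier times. It is orthogonal to $Z_i^*$ by \eqref{eq:orth}, and to $Y_l$ because $|a_l|\le\lambda^{2/5}$. This contradicts Lemma \ref{lem:linear}, and \eqref{eq:core} follows.

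By \eqref{eq:core} and \eqref{eq:rough}, $\dot\xi=o(\lambda^{5/6})$. Moreover, $|f'(W)|\lesssim(\lambda/\delta)^2\delta^{-2}$. We estimate $f'(W)\phi$ by \eqref{eq:core} where $\delta/\lambda$ is bounded, and by \eqref{eq:boot} where it is large. Then \eqref{eq:bounds}, \eqref{eq:phi} and \eqref{eq:N} give
\[
|(\partial_s-\cL)\phi|\le o(1)\lambda^{7/6}\delta^{-17/6}\quad\text{in }\R^6\times[s_0,s_1].
\]
Consider the barrier
\[
\Phi:=\lambda^{7/6}\Big(C_*+\sum_\pm\chi(x^\pm)(\lambda^2+|x^\pm|^2)^{-5/12}\Big).
\]
In $\R^5$ we have $-\Delta(\lambda^2+|x|^2)^{-5/12}\ge(\lambda^2+|x|^2)^{-17/12}$. So \eqref{eq:coord} and \eqref{eq:rough} imply
\[
(\partial_s-\cL)\Phi\ge\lambda^{7/6}\Big(\frac{C_*}2+\sum_\pm\big(c\,\delta_\pm^{-17/6}-C\delta_\pm^{-11/6}\big)\Big)\gtrsim\lambda^{7/6}\delta^{-17/6}
\]
for a large fixed $C_*$. Also $\Phi\asymp\lambda^{7/6}\delta^{-5/6}$, and $|\phi|\lesssim\lambda^{1/15}\Phi$ at $s=s_0$. The maximum principle for bounded functions gives $|\phi|\le o(1)\Phi$.
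\end{proof}

\subsection{Completion of the construction}

\begin{proof}[Proof of Theorem \ref{th:counter}]
Fix $s_0$ large, and let $s_*(\mathbf p)\in[s_0,\infty]$ be the first time at which $|\mathbf b|_\infty\ge1$. We check that \eqref{eq:boot} cannot fail earlier. While \eqref{eq:boot} and $|\mathbf b|_\infty\le1$ hold, Lemma \ref{lem:mod} and \eqref{eq:data} give
\[
\frac19\le\frac{d^{-4}}{\gamma s}\le4,\qquad\Big|\frac\mu{\kappa d^3}-1\Big|\le\frac23,\qquad|\sigma|\le\frac32\lambda.
\]
Together with Lemma \ref{lem:improve}, this improves every bound in \eqref{eq:boot}.

Suppose that $s_*(\mathbf p)<\infty$ for all $\mathbf p$. By \eqref{eq:odes}, whenever a component of $\mathbf b$ equals $\pm1$, its derivative is nonzero and has the same sign. For the components $\lambda^{-2/5}a_l$, this uses $\lambda^{1/2}=o(\lambda^{2/5})$. Hence $s_*$ is continuous, and $\mathbf p\mapsto\mathbf b(s_*(\mathbf p))$ is a continuous map on $[-5/4,5/4]^{n_*+2}$ without zeros. But $\mathbf b(s_0)=\mathbf p+o(1)$. So on the boundary of the cube we have $s_*=s_0$, and the map is close to the identity. Its degree is then $1$, a contradiction. Thus, for some $\mathbf p$, the solution exists and satisfies \eqref{eq:boot} for all $s\ge s_0$.

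For this solution, \eqref{eq:bounds}, \eqref{eq:boot} and $U(0)\ne0$ give
\[
\|w(\cdot,s)\|_{L^\infty}\asymp\lambda^{-3/2}=s^{9/8},\qquad\int_{B_4}w^4dy\asymp\lambda^{-1}=s^{3/4}.
\]
To control the rest, take a smooth $0\le\eta\le1$ with $\eta=0$ in $B_3$ and $\eta=1$ outside $B_4$. Outside $B_3$ we have $|w|\le\lambda^{7/6}=s^{-7/8}$. In $\R^6$,
\[
4w^3\big(\tfrac12y\cdot\nabla w+\tfrac34w\big)=\tfrac12\dv(yw^4).
\]
Therefore
\begin{align*}
\frac d{ds}\int w^4\eta\,dy&\le\int w^4\big(\Delta\eta+\tfrac12y\cdot\nabla\eta\big)dy+4\int|w|^{4/3}w^4\eta\,dy\\
&\le Cs^{-7/2}+4s^{-7/6}\int w^4\eta\,dy.
\end{align*}
By Gronwall's inequality, $\int w^4\eta\,dy$ is bounded. Finally, set $T:=e^{-s_0}$ and
\[
u(x,t):=(T-t)^{-3/4}w\big(x/\sqrt{T-t},-\log(T-t)\big).
\]
Then $u$ solves \eqref{eq:main} and $\int u^4dx=\int w^4dy$, so $u$ has the stated properties.
\end{proof}

\appendix
\section{A linear Liouville lemma}\label{sec:app}

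We keep the notation of Section \ref{sec:counter}.

\begin{lemma}\label{lem:linear}
Let $\psi\in C(\R^5\times(-\infty,0])$ be symmetric with $|\psi|\le C\la X\ra^{-5/6}$. Assume that $\psi_\tau=L\psi+\sum_i\alpha_i(\tau)Z_i$ in the sense of distributions, with bounded $\alpha_i$. If $\int\psi Z_i^*=\int\psi Y_l=0$ for all $i$, $l$ and $\tau$, then $\psi=0$.
\end{lemma}

\begin{proof}
On each interval $[\tau_0-1,\tau_0]$, the function $\psi-\sum_i(\int_{\tau_0}^\tau\alpha_i)Z_i$ solves the homogeneous equation and is $O(\la X\ra^{-5/6})$. By Schauder estimates, $h:=L\psi$ satisfies $|h|\le C\la X\ra^{-5/6}$ and $h_\tau=Lh$. We write Duhamel's formula for the heat operator and let the initial time tend to $-\infty$. This gives
\[
\sup_\tau|h|\le C|X|^{-3}*\big(\la X\ra^{-4}\sup_\tau|h|\big).
\]
Applying this twice, we get first $|h|\lesssim\la X\ra^{-17/6}$ and then $|h|\lesssim\la X\ra^{-3}$.

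So $h$ is bounded in $L^2$. It is symmetric and orthogonal to every $Y_l$, and hence lies in the nonpositive spectral subspace of $L$. By the spectral theorem,
\[
\|Lh(\tau)\|_{L^2}\le\frac{\|h(\tau')\|_{L^2}}{\tau-\tau'}\to0\quad\text{as }\tau'\to-\infty.
\]
Thus $Lh=0$, and $|\nabla h|\lesssim\la X\ra^{-4}$ by elliptic estimates. It follows that
\[
\int h^2\chi(X/K)\,dX=\int\psi\,L\big(\chi(X/K)h\big)dX=O(K^{-5/6})\quad\text{as }K\to\infty.
\]
Hence $L\psi=0$. The same convolution argument gives $\psi=O(\la X\ra^{-3})$. By Proposition \ref{pro:U}, $\psi(\cdot,\tau)$ is a combination of $Z_0$, $Z_1$ and $Z_2$. It vanishes because it is orthogonal to the $Z_i^*$.
\end{proof}

\end{document}
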